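\documentclass[a4paper, 11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate, hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Dyck}{\mathrm{Dyck}}
\newcommand{\Tam}{\mathrm{Tam}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\newtheorem{mconj}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
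\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\title[Rational Catalan singularities and Grassmannians]{Rational Catalan singularities and residual categories of Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all coprime $a$ and $b$, we show that the Fukaya--Seidel category of an isolated quasi-homogeneous singularity with weights $2,\dots,a$ and degree $a+b+1$ is the derived category of the lattice of $(a,b)$-Dyck paths, and also of the rational Tamari lattice. This confirms a prediction of Chapoton. The proof combines a resonant Morsification on a symmetric product with a shortest-path rule for choosing thimbles. The same rule proves Fonarev's conjecture on Lefschetz collections, and the Kuznetsov--Smirnov conjecture on their residual categories, for every Grassmannian.
\end{abstract}

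\maketitle

\section{Introduction}

\subsection{Singularities, posets and Grassmannians}
\label{Statements}

Let $f:\C^n\to\C$ be a quasi-homogeneous polynomial of degree $h$, in variables of weights $d_1,\dots,d_n$, with an isolated critical point. Its Fukaya--Seidel category $\F(f)$ \cite{SeidelBook} has a full exceptional sequence of Lefschetz thimbles, whose length is the Milnor number $\prod (h-d_i)/d_i$. Chapoton \cite{Chapoton23} noticed that many counting formulae have this shape, and proposed that the set being counted should then carry a partial order whose derived category is $\F(f)$. We prove this for the rational Catalan numbers.

Fix coprime integers $a,b\geq 2$ and put $N=a+b$. A lattice path from $(0,0)$ to $(a,b)$, with unit east and north steps, is a \emph{Dyck path} if it stays weakly above the diagonal. By \cite{Bizley} the number of Dyck paths is
\[
r=\frac1N\binom Na=\prod_{i=2}^a\frac{N+1-i}{i}.
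\]
They carry two standard partial orders. In the distributive lattice $\Dyck_{a,b}$, one path is less than another if it lies below it. The rational Tamari lattice $\Tam_{a,b}$ is recalled in Section~\ref{TamariSection}. On the geometric side, a \emph{rational Catalan singularity} of type $(a,b)$ is a quasi-homogeneous polynomial $f(u_2,\dots,u_a)$ of degree $N+1$ with an isolated critical point, where $u_i$ has weight $i$. Its Milnor number is $r$, and Chapoton's proposal reads as follows.

\begin{mconj}
\label{MainConjecture}
If $f$ is a rational Catalan singularity of type $(a,b)$ then there are quasi-equivalences
\[
D^b(\Dyck_{a,b})\simeq\F(f)\simeq D^b(\Tam_{a,b}).
\]
\end{mconj}

\begin{rmk}
We work with $\Z$-graded pretriangulated $A_\infty$-categories over $\C$. The derived category of a poset is that of its incidence algebra.
\end{rmk}

For $b=a+1$ the conjecture goes back to \cite[Section 6]{Chapoton12}. The Fuss--Catalan and rational families are put forward in \cite[Section 4]{Chapoton23}, on the evidence of Coxeter polynomials. We treat the whole two-parameter family.

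\begin{mthm}
\label{Thm1}
Conjecture~\ref{MainConjecture} holds for all coprime $a,b\geq2$.
\end{mthm}

One step of the proof also settles two conjectures in algebraic geometry. For these we allow any $0<a<N$, coprime or not. Let $\cU$ be the tautological subbundle on $\Gr(a,N)$. A Young diagram $\lambda$ with at most $a$ rows and $N-a$ columns corresponds to the subset $\{\lambda_i+a-i\}$ of $\Z/N$, so $\Z/N$ acts on such diagrams by translation. Let $o(\lambda)$ be the length of the orbit of $\lambda$. The diagram is \emph{upper triangular} if $\lambda_i\leq (N-a)(a-i)/a$ for all $i$, and \emph{minimal} if it is the lexicographically least upper triangular diagram in its orbit. Fonarev \cite{Fonarev} showed that the twisted Schur functors
\begin{equation}
\label{FonarevCollection}
\Sigma^\lambda\cU^\vee(k),\qquad \lambda\text{ minimal},\quad 0\leq k<o(\lambda),
\end{equation}
form an exceptional sequence, and conjectured that it is full. Its \emph{rectangular part} consists of the bundles with $o(\lambda)=N$, and the right orthogonal $\cR$ of this part is the \emph{residual category}. Kuznetsov and Smirnov \cite{KS}, guided by the semisimplicity of quantum cohomology, conjectured that $\cR$ is generated by mutually orthogonal exceptional objects.

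\begin{mthm}
\label{Thm2}
For all $0<a<N$ the bundles \eqref{FonarevCollection} generate $D^b(\Gr(a,N))$. The residual category is generated by mutually orthogonal exceptional objects, one for each diagram $\lambda$ with $o(\lambda)<N$.
\end{mthm}

Fonarev proved fullness when $a$ and $N$ are coprime, in which case $\cR=0$. Kuznetsov--Smirnov proved the second statement for prime $a$, assuming the first, and both statements are known for $a\leq3$; see \cite{KS} and its references. We are not aware of an earlier proof in general.

\subsection{Proof outline}

We start with the existence of the singularities, and with the cases in which their categories are familiar.

\begin{ex}
Put $U=1+u_2t^2+\dots+u_at^a$, and let $f$ be the coefficient of $t^{N+1}$ in $U^{N/a}$. At a critical point of $f$ we have $U^{b/a}=V+O(t^N)$ for a polynomial $V$ of degree at most $b$. Then $aUV'-bU'V$ has degree at most $N-2$ and is $O(t^{N-1})$, so it vanishes. Hence $V^a=U^b$, an equation studied in \cite{FGvS}. Coprimality gives $U=(1+ct)^a$, and $c=0$ because $U$ has no linear term. So $f$ is a rational Catalan singularity.
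\end{ex}

\begin{ex}
For $a=2$ we obtain $A_r$, and both posets are chains. For $a=3$ we may take $f$ to be an invertible curve singularity, whose category was computed by Habermann--Smith \cite{HS}. In general the weights cannot be realised by an invertible polynomial \cite[Section 4]{Chapoton23}.
\end{ex}

Our starting point is the \emph{resonant Morsification} of \cite{HS}. There one subtracts a single monomial, obtaining a Morse function which keeps a symmetry by roots of unity but whose critical values may coincide. The symmetry generates thimbles from one another, the coincidences force thimbles to be orthogonal, and orthogonality allows large changes of vanishing paths.

To apply this idea we add a variable $u_1$ of weight $1$, and deform $u_1^{N+1}+f$ to the power sum
\[
F_0=x_1^{N+1}+\dots+x_a^{N+1}\quad\text{on}\quad\Sym^a\C\cong\C^a,
\]
where the $u_i$ are the elementary symmetric functions of the $x_i$. Our resonant Morsification is $F_0-\eps u_1$. Its critical values are the sums of $a$ distinct $N$th roots of unity, and rotation by $2\pi/N$ acts on its thimbles as the Serre functor. We show that one $N$th of a rotationally symmetric basis of thimbles generates a copy of $\F(f)$.

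The obvious symmetric basis depends on the arguments of these sums of roots of unity, and is too irregular to compute with. We therefore place $N$ exits on a circle of radius $R$, and send each set of $a$ roots to the exit which minimises its total distance. Shortest paths to different exits cannot cross, as Monge observed, and a version of this fact shows that the resulting objects form an exceptional sequence. Letting $R$ decrease from $\infty$ to $1$ does not change the category generated by the objects at one exit. At the end these objects are indexed by Dyck paths, and we can write down tilting objects. Theorem~\ref{Thm2} follows from the same minimisation rule, with Bott's theorem in place of plane geometry.

Several ingredients have precedents. Comparing a singularity with a hyperplane section through a linear perturbation is Gabrielov's method \cite{Gabrielov}. Products of arcs in symmetric products, and the exact triangles between them, are due to Auroux \cite{Auroux}. Exterior powers of exceptional bases appear at the level of $K$-theory in \cite{GGI}. Di Dedda \cite{DiDedda}, building on Dyckerhoff--Jasso--Lekili \cite{DJL}, identified $\F(F_0)$ with the derived category of a higher Auslander algebra, and Xing \cite{Xing} showed that in the coprime case this algebra is derived equivalent to a replicated algebra. The closest work is that of Pan \cite{Pan}, who relates Dyck posets to the interlacing algebras of Section~\ref{DyckSection} and realises the latter by selected thimbles in $\F(F_0)$. Pan points out that a model as the entire category of a singularity would need further geometry. Theorem~\ref{Thm1} supplies such a model.

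\subsection{Structure of the paper}

Section~\ref{Symmetric} constructs the basic objects of $\F(F_0)$, and Section~\ref{Exits} sets up the minimisation rule. Section~\ref{AModel} uses these to identify $\F(f)$ with an explicit subcategory of $\F(F_0)$. In Section~\ref{Posets} we find two tilting objects in this subcategory, which proves Theorem~\ref{Thm1}. Section~\ref{Grassmannians} proves Theorem~\ref{Thm2}, and depends only on Lemma~\ref{Replace} and Section~\ref{Costs}.

\section{Thimbles in the symmetric product}
\label{Symmetric}

\subsection{Exceptional sequences and thimbles}

We write $\Hom$ for the total cohomology of a morphism complex, $S$ for the Serre functor, and $\langle\,\cdot\,\rangle$ for the subcategory generated under cones and shifts. Exceptional objects are identified when they are isomorphic up to shift, and shifts are omitted from exact triangles. In an exceptional sequence there are no morphisms from later terms to earlier ones.

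\begin{lem}
\label{Replace}
Suppose two exceptional sequences become equal after deleting one term from each, and that the first is full. Then the second is obtained from the first by mutating the deleted term into its new position. In particular it is full.
\end{lem}
\begin{proof}
Perform this mutation on the first sequence. By fullness, the mutated term generates the subcategory of all objects which satisfy the orthogonality conditions of that position. This subcategory has only one exceptional object.
\end{proof}

Let $F$ be an isolated quasi-homogeneous singularity, and let $G$ be a Morse function obtained by adding terms of lower weight. After rescaling, $G$ is a small perturbation of $F$. A \emph{vanishing path} is an embedded path from a critical value of $G$ to infinity which avoids the other critical values and is eventually straight. It comes with a lift $\theta\in\R$ of its final direction. The path and a critical point over its initial point determine a thimble, which is an exceptional object of $\F(F)$. We use the following standard facts of Picard--Lefschetz theory \cite[Sections 16--18]{SeidelBook}.

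\begin{enumerate}[(T1)]
\item The thimble is locally constant as $G$ and the path vary. This includes perturbations which split the initial critical value, since cycles vanishing at distinct points of one fibre are disjoint. If $F$ also varies, through isolated singularities with fixed weights, the same holds under the induced quasi-equivalences.
\item Take disjoint vanishing paths from all critical values, with directions in an interval of length less than $2\pi$. Their thimbles, ordered anticlockwise at infinity, form a full exceptional sequence in which thimbles over the same path are orthogonal. Hurwitz moves act by mutations.
\item Increasing $\theta$ by $2\pi$ applies $S^{-1}$ to the thimble.
\item If a lower-weight deformation of $F$ has a degenerate critical point, then the thimbles of a local Morsification, continued along one path to infinity, generate a copy of the Fukaya--Seidel category of that germ. Adding the square of a new variable to a germ does not change its category \cite{SeidelSuspension}.
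\end{enumerate}

Here (T3) expresses the fact that mutating the first term of a full exceptional sequence to the end applies $S^{-1}$. There is no monodromy ambiguity in (T1) when $F$ is fixed. Indeed, a meridian of the bifurcation set in the versal deformation acts by the square of a mutation on an orthogonal pair, or by the cube of a mutation on an $A_2$ pair, and both operations are trivial.

\subsection{The $A_N$ singularity}

Let $\cD=\F(x^{N+1})$, which is the derived category of the $A_N$ quiver. Throughout, $g(x)$ denotes $x^{N+1}$ plus terms of degree at most $N-1$. A thimble of $g$ with direction $\theta$ is an arc joining two of the asymptotic directions
\begin{equation}
\label{Labels}
\arg x=\frac{\theta-2\pi m}{N+1},\qquad m=0,\dots,N.
\end{equation}
This identifies the exceptional objects of $\cD$ with the chords $(i,j)$, $0\leq i<j\leq N$, of an $(N+1)$-gon. The Serre functor subtracts $1$ from each label modulo $N+1$. The space $\Hom((i,j),(k,l))$ is one-dimensional if $i\leq k<j\leq l$ or $k<i\leq l<j$, and vanishes otherwise. In particular, for $\alpha=(i,j)$ and $\beta=(k,l)$,
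\begin{equation}
\label{Endpoints}
\Hom(\alpha,\beta)\neq0\implies\alpha\text{ has an end in }(k,l]\text{ and }\beta\text{ has an end in }[i,j).
\end{equation}
The three sides of a triangle form an exact triangle.

A set of chords can be ordered as an exceptional sequence if and only if it is a noncrossing forest, and the permitted orders are those which induce the rotational order on the edges at each vertex \cite{Araya}. From now on \emph{forest} means noncrossing forest. In $\cD$, or in any subcategory generated by a forest, every exceptional sequence extends to a full one, and mutations act transitively on the full ones \cite{CB}.

Finally, the map sending $g$ to its critical values is proper, and is a covering over the configurations of $N$ distinct points. Given such a configuration and a system of paths, taking thimbles identifies the fibre with the set of full exceptional sequences in $\cD$. This follows from \cite{Looijenga} and the Riemann existence theorem.

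\subsection{The basic objects}

Let $G_g=g(x_1)+\dots+g(x_a)$, viewed as a function of the monic polynomial $P=\prod(x-x_i)$. It differs from $F_0$ by terms of lower weight. Integrating over a large circle, we have $2\pi\ii\, G_g=\oint g\,d\log P$. So the derivative of $2\pi\ii\, G_g$ in the direction of a polynomial $Q$ of degree less than $a$ is $-\oint g'Q\,dx/P$, and $P$ is a critical point exactly when it divides $g'$.

In particular $F_0$ has an isolated singularity, and we put $\cC=\F(F_0)$. If $g$ is Morse, with critical values $v_1,\dots,v_N$, then $G_g$ is Morse. Its critical points are indexed by the $a$-element subsets $I$ of $\{1,\dots,N\}$, and have values $c_I=\sum_{i\in I}v_i$.

\begin{prop}
\label{Exterior}
To each full exceptional sequence $T=(T_1,\dots,T_N)$ in $\cD$ one can attach objects $L_I(T)$ of $\cC$ with the following properties.
\begin{enumerate}[(i)]
\item For any reals $y_1<\dots<y_N$, the $L_I(T)$ form a full exceptional sequence when ordered by $\sum_{i\in I}y_i$.
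\item Mutating the pair $(T_i,T_{i+1})$ applies the same kind of mutation to each pair $(L_{K\cup\{i\}},L_{K\cup\{i+1\}})$ with $i,i+1\notin K$, and fixes the other $L_I$. If $\Hom(T_i,T_{i+1})\neq0$ then each of these pairs has a one-dimensional morphism space.
\item Suppose $T$ is the sequence of thimbles of $g$ along $N$ disjoint rays of direction $\theta$. If the ray from $c_I$ of direction $\theta$ is a vanishing path for $G_g$, then the thimble of $I$ along it is $L_I(T)$.
\item $SL_I(T)=L_I(ST)$.
\end{enumerate}
\end{prop}
\begin{proof}
Given $y_1<\dots<y_N$, let $g$ be the polynomial with critical values $v_i=\ii y_i$ whose thimbles along rays of direction $0$ are $T$. All the $c_I$ are imaginary, so the horizontal rays from them are vanishing paths, even when some of them coincide. Define $L_I(T)$ to be the corresponding thimbles. The $y$ range over a connected set on which $G_g$ stays Morse, so by (T1) the result is independent of $y$. Now (i) follows from (T2).

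For (ii), choose $y$ so that $y_{i+1}-y_i$ is much smaller than all other gaps between the $c_I$, and exchange $v_i$ and $v_{i+1}$ by a half-turn about their midpoint. Each pair $c_{K\cup\{i\}}$, $c_{K\cup\{i+1\}}$ makes the same half-turn, and the other $c_I$ stay fixed. So the horizontal rays undergo the same Hurwitz move for $g$ and for each of these pairs. Now let $y_{i+1}-y_i$ tend to $0$. If $\Hom(T_i,T_{i+1})\neq0$ then the two critical points of $g$ merge into an $A_2$ point. The same then happens to the critical points $K\cup\{i\}$ and $K\cup\{i+1\}$ of $G_g$, and (T4) gives the last claim.

For (iii), the family $e^{-\ii t}g(e^{\ii t/(N+1)}x)$ reduces us to $\theta=0$. Then shrink the real parts of the $v_i$ linearly to zero. The horizontal ray from $c_I$ remains a vanishing path throughout, so (T1) applies. Taking $\theta=2\pi$ in (iii) and using (T3) gives (iv).
\end{proof}

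The object $L_I(T)$ depends only on the subcategory $\langle T_i:i\in I\rangle$. To see this, move the terms indexed by $I$ to the front by mutating the other terms through them. By (ii) this does not change the object. Nor do mutations among the first $a$ terms or among the last $N-a$ terms, and these act transitively on the remaining choices. We therefore write $L(\Gamma)$ for the object attached to a forest $\Gamma$ with $a$ edges. It depends only on $\langle\Gamma\rangle$, and by (iv) it is fixed by $S^{N+1}$.

\subsection{Morphisms between the basic objects}

All our computations in $\cC$ rest on the next two lemmas.

\begin{lem}
\label{Triangle}
Let $p<q<s$, and let $\Gamma$ be a set of $a-1$ chords. Suppose that $\Gamma\cup\{(p,q),(p,s)\}$ is a forest with $a+1$ edges, none of which crosses $(q,s)$. Then there is an exact triangle
\[
L(\Gamma\cup\{(p,q)\})\to L(\Gamma\cup\{(p,s)\})\to L(\Gamma\cup\{(q,s)\})\to.
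\]
\end{lem}
\begin{proof}
The edges $(p,q)$ and $(p,s)$ are consecutive at $p$, since an edge between them would cross $(q,s)$. As there are no cycles, the forest has an exceptional order in which they are adjacent. Extend it to a full sequence, mutate $(p,q)$ through $(p,s)$, and apply Proposition~\ref{Exterior}(ii).
\end{proof}

\begin{lem}
\label{Vanishing}
Let $\Gamma$ and $\Gamma'$ be forests with $a$ edges.
\begin{enumerate}[(i)]
\item If there are forests $\Delta\subset\langle\Gamma\rangle$ and $\Delta'\subset\langle\Gamma'\rangle$ with $\Hom(\Delta,\Delta')=0$ and $|\Delta|+|\Delta'|>a$, then $\Hom(L(\Gamma),L(\Gamma'))=0$.
\item If $\Hom(L(\Gamma),L(\Gamma'))\neq0$ then there is a bijection $\pi:\Gamma\to\Gamma'$ with $\Hom(\alpha,\pi\alpha)\neq0$ for all $\alpha$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), choose a full exceptional sequence $T$ which begins with $\Delta'$ and ends with $\Delta$. Consider the subcategory generated by the $L_I(T)$ for which $I$ contains all positions of $\Delta$. By Proposition~\ref{Exterior}(ii) it is unchanged by mutations among the other terms of $T$. Such mutations can arrange that the last $a$ terms generate $\langle\Gamma\rangle$, so this subcategory contains $L(\Gamma)$. Likewise $L(\Gamma')$ is generated by the $L_J(T)$ for which $J$ contains all positions of $\Delta'$.

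Take $y_i$ close to $1$ on the positions of $\Delta$ and close to $0$ elsewhere. The sum over $I$ is close to $|\Delta|$, while the sum over $J$ is close to an integer which is at most $a-|\Delta'|<|\Delta|$. So $\Hom(L_I(T),L_J(T))=0$ by Proposition~\ref{Exterior}(i). Part (ii) follows from (i) and Hall's marriage theorem.
\end{proof}

\section{Choosing exits}
\label{Exits}

\subsection{Cost functions}
\label{Costs}

In this subsection $a$ and $N$ need not be coprime. Consider a proper pretriangulated category with an autoequivalence $\Phi$ and a full exceptional sequence $X=(X_I)$, indexed in some order by the $a$-element subsets of $\Z/N$. For an integer $k$, which we call an \emph{exit}, put
\[
X(I,k)=\Phi^kX_{I-k}.
\]
Order the pairs $(I,k)$ first by $k$, and then by the position of $X_{I-k}$ in $X$. The translation $(I,k)+j=(I+j,k+j)$ preserves this order, and acts on objects by $\Phi^j$.

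A \emph{cost function} is a map $\phi:\Z/N\to\R$. Put $\phi(I,k)=\sum_{i\in I}\phi(i-k)$, and call $(I,k)$ \emph{optimal} if $k$ minimises $\phi(I,\,\cdot\,)$. We say that $\phi$ is \emph{admissible} for $X$ if, whenever $I\neq J$ and $k<l<k+N$,
\begin{equation}
\label{Monge}
\Hom(X(J,l),X(I,k))\neq0\implies\phi(I,k)+\phi(J,l)>\phi(I,l)+\phi(J,k).
\end{equation}
The admissible cost functions form a convex set.

\begin{prop}
\label{Selection}
Let $\phi$ be admissible. For each $I$ choose any optimal pair $(I,k_I)$ with $0\leq k_I<N$. Then the objects $X(I,k_I)$ form a full exceptional sequence.
\end{prop}
\begin{proof}
We prove the same statement after adding a penalty $t\geq0$ to $\phi(I,k)$ for $k=1,\dots,N-1$. The penalty cancels from \eqref{Monge}. If $(I,k)$ and $(J,l)$ are both optimal then the inequality in \eqref{Monge} fails. Since $\Phi^kX$ is exceptional for each $k$, every choice of optimal pairs therefore gives an exceptional sequence.

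For fixed $t$, we can pass between any two choices by changing one $k_I$ at a time. By Lemma~\ref{Replace}, either all choices give full sequences or none does. A choice for $t'$ sufficiently close to $t$ is also a choice for $t$, so this alternative is locally constant in $t$. For large $t$ every $k_I$ is $0$, and the sequence is $X$ itself.
\end{proof}

\subsection{Blocks}

Now assume that $a$ and $N$ are coprime, that $\Phi=S$, and that $S^{N+1}$ fixes each $X_I$. A \emph{block} is a sequence $E=(E_1,\dots,E_r)$ of objects fixed by $S^{N+1}$ such that $(E,SE,\dots,S^{N-1}E)$ is a full exceptional sequence. Its \emph{rotation} is $(E_2,\dots,E_r,SE_1)$. The following is a form of the reflection equivalence for one-point extensions; compare \cite{TW}.

\begin{lem}
\label{Rotation}
Mutations, rotation and inverse rotation send blocks to blocks. They preserve $\langle E\rangle$ up to quasi-equivalence.
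\end{lem}
\begin{proof}
For mutations this holds because $S$ commutes with them. Rotation removes $E_1$ from the start of the full sequence and appends $S^NE_1=S^{-1}E_1$. This is the mutation of $E_1$ to the end, so the result is a block. The inverse is similar.

Let $\cB=\langle E_2,\dots,E_r\rangle$. Left mutation through $E_1$ is a fully faithful functor $\mathbb{L}$ on $\cB$, with a natural triangle $\hom(E_1,Y)\otimes E_1\to Y\to\mathbb{L}Y$. Since $\Hom(\cB,E_1)=0$, we obtain quasi-isomorphisms of $\cB$-modules
\[
\hom(\mathbb{L}Y,E_1[1])\simeq\hom(E_1,Y)^\vee\simeq\hom(Y,SE_1).
\]
Thus $\langle E\rangle=\langle\mathbb{L}\cB,E_1\rangle$ and $\langle\cB,SE_1\rangle$ are both obtained by gluing one exceptional object to $\cB$ along the same module.
\end{proof}

By coprimality, $\Z/N$ acts freely on the subsets $I$. Given an admissible $\phi$, choose one subset in each orbit and one optimal pair for it, and take all translates of these pairs. We call this a \emph{symmetric choice}. By Proposition~\ref{Selection}, the chosen objects with exit $0$ form a block. All the chosen objects together form a doubly infinite sequence, in which any $r$ consecutive terms form an iterated rotation of this block.

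\begin{prop}
\label{Invariance}
Suppose $X$ has an admissible cost function. Up to quasi-equivalence, the category generated by the block of a symmetric choice depends neither on the choice nor on the admissible cost function. We denote it by $\cA(X)$.
\end{prop}
\begin{proof}
A symmetric choice for a cost function close to $\phi$ is also one for $\phi$. By convexity it is therefore enough to fix $\phi$ and compare two choices which differ on a single orbit. Say they contain $p=(I,0)$ and $p'=(I,k)$ respectively, where $0<k<N$. Exchanging the two choices replaces $(p,p')$ by a translate of $(p',p+N)$. Also $p'\neq p+k$, since the action is free. So we may assume that either $k<N/2$, or $k=N/2$ and $p'<p+k$.

We now make an auxiliary choice which is not symmetric. On the other orbits keep the given pairs with exits in $[0,N)$. For the subset $I+j$, where $0<j<N$, take $p+j$ if $p+j>p'$, and take $p'+j$ otherwise. In the second case $j\leq k$, and our assumption gives $j+k<N$. So all these pairs are optimal, have exits in $[0,N)$, and come after $p'$. By Proposition~\ref{Selection}, adding either $p$ or $p'$ gives a full exceptional sequence. Lemma~\ref{Replace} then shows that $X(p')$ is the mutation of $X(p)$ through the chosen objects $Y_1,\dots,Y_m$ of the \emph{other} orbits which lie between $p$ and $p'$.

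Return to the doubly infinite sequence of the first choice. Mutate all the terms $S^jX(p)$ simultaneously one step to the right, and do this $m$ times. Each step is a mutation in a suitably rotated block. The term $X(p)$ passes through exactly $Y_1,\dots,Y_m$, so we arrive at the sequence of the second choice. Now apply Lemma~\ref{Rotation}.
\end{proof}

\section{A-model for rational Catalan singularities}
\label{AModel}

\subsection{A resonant Morsification}

Let $\zeta=e^{2\pi\ii/N}$. Take $g=x^{N+1}-\eps x$, with $\eps$ scaled so that the critical values are the roots of unity $\zeta^i$, $i\in\Z/N$. Then $G_g=F_0-\eps u_1$ is Morse, with critical values $c_I=\sum_{i\in I}\zeta^i$. These may coincide or vanish.

Fix a generic $\theta\in(0,2\pi/N)$, and put $\theta_k=\theta+2\pi k/N$ and $\omega_k=e^{\ii\theta_k}$. In particular, no non-zero difference $c_I-c_J$ is parallel to any $\omega_k$. For $1\leq R<\infty$, let $\gamma^R_{i,k}$ be the path which runs straight from $\zeta^i$ to $R\omega_k$ and then radially outwards, with direction $\theta_k$. Let $\gamma^\infty_{i,k}$ be the ray from $\zeta^i$ with direction $\theta_k$. Call $R$ \emph{special} if $R\omega_0$ is collinear with two of the roots. There are finitely many special values, and $1$ and $\infty$ are not among them.

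For non-special $R$ let $T^R_{i,k}\in\cD$ be the thimble of $\gamma^R_{i,k}$. For fixed $k$ these form a full exceptional sequence, as one sees by slightly separating the tails of the paths. We have $g(\zeta x)=\zeta g(x)$, and multiplication by $\zeta$ carries the direction \eqref{Labels} with data $(\theta_k,m)$ to the one with data $(\theta_{k+1},m-1)$. Hence $T^R_{i+1,k+1}=ST^R_{i,k}$. We apply Section~\ref{Exits} to the objects $X^R_I=L(\{T^R_{i,0}:i\in I\})$. By Proposition~\ref{Exterior}(iv),
\[
X^R(I,k)=L(\{T^R_{i,k}:i\in I\}).
\]
Writing $z\cdot z'$ for the Euclidean inner product on $\C$, define
\[
\phi_R(i)=|\zeta^i-R\omega_0|\quad\text{for }R<\infty,\qquad\phi_\infty(i)=-\zeta^i\cdot\omega_0.
\]
Also let $\psi(i)$ be the representative of $i$ in $\{1,\dots,N\}$.

\begin{lem}
\label{Admissible}
\begin{enumerate}[(i)]
\item The function $\phi_\infty$ is admissible for $X^\infty$.
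\item For any finite $R_0\geq1$, the function $\phi_{R_0}$ is admissible for $X^R$ whenever $R$ is non-special and sufficiently close to $R_0$.
\item The function $\phi_1+t\psi$ is admissible for $X^1$ for every real $t$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose $\Hom(X^R(J,l),X^R(I,k))\neq0$, where $I\neq J$ and $k<l<k+N$. Lemma~\ref{Vanishing}(ii) matches the elements $j\in J$ with the elements $i\in I$ so that $\Hom(T^R_{j,l},T^R_{i,k})\neq0$. By (T2), the paths $\gamma^R_{i,k}$ and $\gamma^R_{j,l}$ of a matched pair must meet. Pairs with $i=j$ contribute equally to the two sides of the inequality in \eqref{Monge}, and some pair has $i\neq j$. So it suffices to prove
\begin{equation}
\label{OnePair}
\phi(i-k)+\phi(j-l)>\phi(i-l)+\phi(j-k)
\end{equation}
when $i\neq j$ and the two paths meet.

In (i) we have $\zeta^i+s\omega_k=\zeta^j+s'\omega_l$ with $s,s'\geq0$ not both zero. The left side of \eqref{OnePair} exceeds the right by $(s+s')(1-\omega_k\cdot\omega_l)>0$.

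In (ii) the segments $[\zeta^i,R\omega_k]$ and $[\zeta^j,R\omega_l]$ meet. Disjointness is an open condition, so the segments for $R_0$ also meet, say at $z$. Adding the triangle inequalities for the routes from $\zeta^i$ to $R_0\omega_l$ and from $\zeta^j$ to $R_0\omega_k$ via $z$ gives the weak form of \eqref{OnePair}. We may assume $z\neq\zeta^i$. Equality would put both $R_0\omega_k$ and $R_0\omega_l$ on the open ray from $\zeta^i$ through $z$, but this ray meets the circle of radius $R_0$ only once.

In (iii), two crossing chords force $\zeta^i$ and $\zeta^j$ to lie on the same side of the chord $[\omega_k,\omega_l]$. The difference $\psi(i-k)-\psi(i-l)$ depends only on this side. So $\psi$ contributes equally to the two sides of \eqref{OnePair}, and the claim follows from the inequality for $\phi_1$.
\end{proof}

\subsection{Recovering the singularity}

\begin{prop}
\label{Recover}
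Every rational Catalan singularity $f$ of type $(a,b)$ satisfies $\F(f)\simeq\cA(X^\infty)$.
\end{prop}
\begin{proof}
Consider the isolated quasi-homogeneous singularities $F(u_1,\dots,u_a)$ of degree $N+1$. They have Milnor number $Nr$, and the set of critical values of $F-\eps u_1$ is invariant under multiplication by $\zeta$. Let $\Omega$ be the Zariski open set of those $F$ for which there are $Nr$ distinct critical values. These values are then non-zero, because the non-zero ones come in orbits of size $N$.

The set $\Omega$ is non-empty, and hence connected and dense. Indeed, let $h$ be a generic lower-weight perturbation of $f+1$, so that it has $r$ distinct non-zero critical values $e_j$, and put $F=u_1^{N+1}h(u_2/u_1^2,\dots,u_a/u_1^a)$. Then $F-\eps u_1$ has a critical point for each solution of $(N+1)e_ju_1^N=\eps$, with value $-N\eps u_1/(N+1)$, and these $Nr$ values are distinct.

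For $F\in\Omega$, call a system of paths as in (T2) \emph{symmetric} if it is invariant under multiplication by $\zeta$. Call it \emph{good} if moreover its thimbles have the form $(E,SE,\dots,S^{N-1}E)$, where $E$ is a block with $\langle E\rangle\simeq\cA(X^\infty)$. We claim that every symmetric system is good.

First take $F\in\Omega$ close to $F_0$, with critical values $c'_I$ close to $c_I$, so that $c'_{I+1}=\zeta c'_I$. Multiplying $F$ by a phase rotates these values. We may therefore assume that no difference of two of them is parallel to any $\omega_k$, and that each $c'_I$ lies in one of the open sectors $|\arg z-\theta_k|<\pi/N$, say for $k=k_I\in[0,N)$. Then $c_I$ lies in the closure of this sector, which means that $(I,k_I)$ is optimal for $\phi_\infty$. These pairs and their translates form a symmetric choice. The rays from the $c'_I$ with directions $\theta_{k_I}$ stay in their sectors, so they form a symmetric system. By Proposition~\ref{Exterior}(iii) and (T1) their thimbles are the $X^\infty(I,k_I)$. Hence this system is good.

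Along a path in $\Omega$, the motion of the critical values extends to an equivariant isotopy of the plane. By (T1), every $F\in\Omega$ therefore has a good system. Under $z\mapsto z^N$, symmetric systems correspond to systems of $r$ disjoint paths in $\C\setminus\{0\}$ from $r$ marked points to infinity. The annular braid group acts transitively on their isotopy classes, and is generated by the Hurwitz moves among the $r$ paths together with their cyclic relabelling \cite{KentPeifer}. For a good system these moves are mutation and rotation of the block, by (T2) and (T3). So Lemma~\ref{Rotation} proves the claim.

Finally take $F\in\Omega$ close to $u_1^{N+1}+f$. The function $u_1^{N+1}-\eps u_1+f$ has one critical point over each $\zeta^i$, and its germ there is $f$ plus a square. Choose local vanishing paths for the $r$ critical values of $F-\eps u_1$ near $1$, continue them radially outwards, and rotate them to obtain a symmetric system. This system is good, and by (T4) its block generates $\F(f)$.
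\end{proof}

\subsection{Modifying the vanishing paths}

\begin{lem}
\label{Shrink}
We have $\cA(X^\infty)\simeq\cA(X^1)$.
\end{lem}
\begin{proof}
The objects $X^R_I$ are locally constant for non-special $R$, and equal $X^\infty_I$ for large $R$. So we need only cross a special value $R_0$. There are some disjoint pairs $(i,j)$ for which $\zeta^j$ lies on the segment from $\zeta^i$ to $R_0\omega_0$. As $R$ crosses $R_0$, each such $T^R_{i,0}$ is mutated through its neighbour $T^R_{j,0}$.

By Lemma~\ref{Admissible}(ii) we may use the cost function $\phi_{R_0}$, and the same symmetric choice, on both sides. Let $\mathcal{J}$ be the set of $I$ for which $(I,0)$ is chosen. For $(i,j)$ as above and $k\not\equiv0$ modulo $N$, the strict triangle inequality gives
\[
\phi_{R_0}(i-k)-\phi_{R_0}(j-k)<|\zeta^i-\zeta^j|=\phi_{R_0}(i)-\phi_{R_0}(j).
\]
Suppose $I\in\mathcal{J}$ contains $i$ but not $j$, and let $I'$ be obtained by replacing $i$ with $j$. The inequality shows that $0$ is the only optimal exit for $I'$ modulo $N$, so $I'\in\mathcal{J}$.

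Now perform the mutations one pair at a time. By Proposition~\ref{Exterior}(ii), the objects indexed by $\mathcal{J}$ which change are those of such sets $I$, and each is mutated through the object of $I'$. So the subcategory $\langle X^R_I:I\in\mathcal{J}\rangle$ is the same on both sides.
\end{proof}

It remains to describe the case $R=1$. Over the open unit disc $g$ is a trivial covering with $N+1$ sheets. Multiplication by $\zeta$ preserves the sheet through $0$. Some critical point joins this sheet to another, because the $x$-plane is connected, and by symmetry they all do. So the chords $T^1_{i,0}$ share a vertex. Their anticlockwise order at infinity is $i=N,N-1,\dots,1$. After applying a power of $S$ we may thus assume that $T^1_{i,0}=(N-i,N)$.

Number the steps of a lattice path by $0,\dots,N-1$, and identify the path with the set $K=\{k_1<\dots<k_a\}$ of its east steps. A path $K'$ lies weakly above $K$ exactly when $K\leq K'$ componentwise. Put
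\[
P_K=L(\{(k,N):k\in K\}),\qquad\cP=\langle P_K:K\text{ is a Dyck path}\rangle.
\]
Then $X^1_I=P_K$ for $K=N-I$, where $I\subset\{1,\dots,N\}$. For $0<k<N$ we have
\[
\psi(I,k)-\psi(I,0)=N\,|I\cap[1,k]|-ak,
\]
which is non-zero by coprimality. So for large $t$, the pair $(I,0)$ is optimal for $\phi_1+t\psi$ exactly when all these numbers are positive, and then $0$ is the only optimal exit modulo $N$. The condition says that for each $k$ the last $k$ steps of $K$ include more than $ak/N$ east steps, which means that $K$ is a Dyck path. By Lemma~\ref{Admissible}(iii) we get $\cA(X^1)\simeq\cP$. Together with Proposition~\ref{Recover} and Lemma~\ref{Shrink}, this proves the following.

\begin{prop}
\label{Subcategory}
There is a quasi-equivalence $\F(f)\simeq\cP$.\qed
\end{prop}

\section{Dyck and Tamari lattices}
\label{Posets}

\subsection{Morphisms between the $P_K$}
\label{DyckSection}

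Say that $(K,K')$ is \emph{interlacing} if
\[
k_1\leq k'_1<k_2\leq k'_2<\dots<k_a\leq k'_a.
\]
Otherwise $\Hom(P_K,P_{K'})$ vanishes, by Lemma~\ref{Vanishing}(i) and \eqref{Endpoints}. Indeed, if $k'_j<k_j$ we take $\Delta=\{(k_i,N)\}_{i\geq j}$ and $\Delta'=\{(k'_i,N)\}_{i\leq j}$. If $k'_j\geq k_{j+1}$ we take $\Delta=\{(k_i,k_{i+1})\}_{i\leq j}$ and $\Delta'=\{(k'_i,N)\}_{i\geq j}$.

Suppose $K''$ covers $K'$, with an element $k$ replaced by $k+1$. Lemma~\ref{Triangle} gives a morphism $P_{K'}\to P_{K''}$ whose cone is the object of a forest containing $(k,k+1)$. If both $(K,K')$ and $(K,K'')$ are interlacing then $k+1\notin K$. So there are no morphisms from $P_K$ to this cone, by Lemma~\ref{Vanishing}(i) with $\Delta'=\{(k,k+1)\}$. By induction, $\Hom(P_K,P_{K'})$ is one-dimensional for each interlacing pair, and is spanned by the composition along any saturated chain from $K$ to $K'$.

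We now choose shifts of the objects, and generators for the covers, so that all generators have degree $0$ and all squares commute. We do so by induction on the rank in $\Dyck_{a,b}$. Let $K_1,\dots,K_m$ be the Dyck paths covered by $K$. Shift $P_K$ so that $\Hom(P_{K_1},P_K)$ lies in degree $0$, and choose a generator. For $s>1$ choose the generator from $P_{K_s}$ so that the square from $K_1\wedge K_s$ to $K$ commutes. For distinct $s,t>1$, the square from $K_s\wedge K_t$ to $K$ is a face of a cube whose other five faces commute. It commutes as well, because $(K_1\wedge K_s\wedge K_t,K)$ is interlacing and so the diagonal of the cube is non-zero.

Any two saturated chains with the same ends are related by squares. Hence the endomorphism algebra of $\bigoplus P_K$ is the quotient $\Lambda$ of the incidence algebra of $\Dyck_{a,b}$ by the non-interlacing pairs. It lies in degree $0$, so it is formal. This gives the following lemma, which agrees with the computations of \cite{DJL,DiDedda}.

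\begin{lem}
\label{Interlacing}
There is a quasi-equivalence $\cP\simeq D^b(\Lambda)$.\qed
\end{lem}

\subsection{Removing the zero relations}

The next argument iterates the tilting construction of Chapoton--Ladkani--Rognerud \cite[Theorem 3.1]{CLR}; see also \cite{Pan}. Encode a path by the heights $n_j=k_j-j+1$ of its east steps. Dyck paths are then the weakly increasing sequences with $jb/a\leq n_j\leq b$. A pair $n\leq n'$ is interlacing when $n'_i\leq n_{i+1}$ for all $i<a$. Let $\Lambda_j$ be the quotient of the incidence algebra in which this condition is imposed only for $i\leq j$. Thus $\Lambda_0$ is the incidence algebra and $\Lambda_{a-1}=\Lambda$.

\begin{lem}
\label{Removing}
For $0<j<a$ there is a quasi-equivalence $D^b(\Lambda_{j-1})\simeq D^b(\Lambda_j)$.
\end{lem}
\begin{proof}
Let $A$ be the linear category on the truncations $x=(n_1,\dots,n_j)$, with the interlacing conditions imposed for $i<j$. Let $B$ be the incidence category of the truncations $y=(n_{j+1},\dots,n_a)$. Write $A_m\subset A$ for the full subcategory where $n_j\leq m$, and put $m(y)=n_{j+1}$. Then $\Lambda_{j-1}$ is the full subcategory of $A\otimes B$ on the pairs $(x,y)$ with $x\in A_{m(y)}$.

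For $x\in A_m$ the projective module $A(-,x)$ is supported on $A_m$, so $D^b(A_m)$ embeds fully faithfully in $D^b(A)$. It is also generated by the injective $A_m$-modules $J^m_x$, which are the parts of the modules $A(x,-)^\vee$ supported on $A_m$. Hence the two collections
\[
A(-,x)\otimes B(-,y)\qquad\text{and}\qquad J^{m(y)}_x\otimes B(-,y),\qquad x\in A_{m(y)},
\]
generate the same subcategory of $D^b(A\otimes B)$. The first has endomorphism algebra $\Lambda_{j-1}$. For $m\leq m'$ we have $\Hom(J^m_x,J^{m'}_{x'})=J^m_x(x')^\vee$, in degree $0$. This is $A(x,x')$ if $x'\in A_m$ and zero otherwise, and composition is induced from $A$. So the second collection has endomorphism algebra $\Lambda_j$.
\end{proof}

Proposition~\ref{Subcategory} and Lemmas~\ref{Interlacing} and~\ref{Removing} now yield the first half of our main theorem.

\begin{thm}[Theorem~\ref{Thm1}, Dyck case]
There is a quasi-equivalence $\F(f)\simeq D^b(\Dyck_{a,b})$.\qed
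\end{thm}

\subsection{Morphisms between the Tamari objects}
\label{TamariSection}

For a lattice path $K$, let $\Tam(K)$ be the set of maps $w:K\to\{0,\dots,N\}\setminus K$ such that, for $p,q\in K$,
\[
p<w(p),\qquad\text{and}\qquad p<q<w(p)\implies w(q)\leq w(p).
\]
Order it pointwise. These maps are the bracket vectors of Ceballos--Padrol--Sarmiento \cite{CPS} with the fixed entries omitted, and they prove that this poset is the Tamari lattice of the path $K$. The rational Tamari lattice is $\Tam_{a,b}=\Tam(\nu)$, where $\nu$ is the lowest Dyck path.

The chords $(p,w(p))$ do not cross. They contain no cycle, since each vertex is the left end of at most one of them. So they form a forest $\Gamma_w$, and we put $L_w=L(\Gamma_w)$.

\begin{lem}
\label{TamariAlgebra}
After suitable shifts, the endomorphism algebra of $\bigoplus_{w\in\Tam(\nu)}L_w$ is the incidence algebra of $\Tam(\nu)$, in degree $0$.
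\end{lem}
\begin{proof}
Suppose $w(p)>w'(p)=q$ for some $p$, and let $m=|\nu\cap[p,q]|$. Then $\Gamma_{w'}$ has $m$ edges inside $[p,q]$. The only edges of $\Gamma_w$ with an end in $(p,q]$ are the $m-1$ which start there. So $\Hom(L_w,L_{w'})=0$, by \eqref{Endpoints} and Lemma~\ref{Vanishing}(i).

If $w<w'$, let $p$ be the least point at which they differ. Replacing $w(p)$ by $w'(p)$ gives another element of $\Tam(\nu)$. So comparable elements are joined by increasing chains in which one value changes at a time. Consider one step $w<w'$ of such a chain, with $w(p)=x$ and $w'(p)=x'$, and let $\Gamma$ be the set of common edges. None of these touches $p$, so none crosses $(x,x')$. Also $\Gamma\cup\{(p,x),(x,x')\}$ has no cycle, as its left ends are distinct. Lemma~\ref{Triangle} therefore gives a morphism $L_w\to L_{w'}$ with cone $Z=L(\Gamma\cup\{(x,x')\})$.

Let $v\leq w$, and now put $q=v(p)\leq x$ and $m=|\nu\cap[p,q]|$. Then $\Gamma_v$ has $m$ edges inside $[p,q]$. The only edges of $\Gamma\cup\{(x,x')\}$ with an end in $[p,q)$ are the $m-1$ which start in $(p,q)$. So $\Hom(L_v,Z)=0$, and composition gives an isomorphism $\Hom(L_v,L_w)\to\Hom(L_v,L_{w'})$.

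By induction, $\Hom(L_v,L_w)$ is one-dimensional whenever $v\leq w$, and all compositions of generators are non-zero. The poset has a least element $w_0$, which sends each $p$ to the next vertex outside $\nu$. Shift each $L_w$ so that $\Hom(L_{w_0},L_w)$ has a generator $e_w$ in degree $0$. The morphisms $e_{v,w}$ defined by $e_{v,w}\circ e_v=e_w$ then multiply as in the incidence algebra.
\end{proof}

\subsection{Generation}

Let $\cT_K=\langle L_w:w\in\Tam(K)\rangle$.

\begin{lem}
\label{Generation}
We have $\cT_\nu=\cP$.
\end{lem}
\begin{proof}
The $P_K$, for all lattice paths $K$, form a full exceptional sequence in which the Dyck paths may be placed last. If $K$ is not a Dyck path then $k_j<\nu_j$ for some $j$. For $w\in\Tam(\nu)$, apply Lemma~\ref{Vanishing}(i) with $\Delta=\{(\nu_i,w(\nu_i))\}_{i\geq j}$ and $\Delta'=\{(k_i,N)\}_{i\leq j}$. This gives $\Hom(L_w,P_K)=0$, so $\cT_\nu\subset\cP$.

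The constant map $w=N$ shows that $P_K\in\cT_K$. For the reverse inclusion it is therefore enough to show that $\cT_{K'}\subset\cT_K$ when $K'$ is obtained from $K$ by replacing $p$ with $p+1$. Let $w\in\Tam(K')$ and $x=w(p+1)$, and let $\Gamma$ consist of the edges of $\Gamma_w$ other than $(p+1,x)$. No edge of $\Gamma$ touches $p+1$ or starts at $p$. So Lemma~\ref{Triangle} applies to the vertices $p$, $p+1$, $x$, and expresses $L_w$ as a cone on the two objects $L(\Gamma\cup\{(p,y)\})$ with $y\in\{p+1,x\}$.

In the forest $\Gamma\cup\{(p,y)\}$, replace each edge $(i,p)$ by $(i,y)$. This does not change the subcategory of $\cD$ which it generates. The new edges cross nothing, since any edge of $\Gamma$ passing over $p$ ends at or beyond $x$. So the result is the forest of an element of $\Tam(K)$, and both objects lie in $\cT_K$.
\end{proof}

The algebra in Lemma~\ref{TamariAlgebra} is formal, since it lies in degree $0$. With Lemma~\ref{Generation} and Proposition~\ref{Subcategory}, this completes the proof of Theorem~\ref{Thm1}.

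\begin{thm}[Theorem~\ref{Thm1}, Tamari case]
There is a quasi-equivalence $\F(f)\simeq D^b(\Tam_{a,b})$.\qed
\end{thm}

\section{Grassmannians}
\label{Grassmannians}

\subsection{Convex cost functions}

Now let $0<a<N$ be arbitrary. For $I=\{\lambda_i+a-i\}\subset\{0,\dots,N-1\}$ put $X_I=\Sigma^\lambda\cU^\vee$. Ordered by $|\lambda|$, these bundles form a full exceptional sequence in $D^b(\Gr(a,N))$ \cite{Kapranov}. We apply Section~\ref{Costs} with $\Phi$ the twist by $\mathcal{O}(1)=\det\cU^\vee$. Thus $X(I,k)=\Sigma^\mu\cU^\vee$, where $\{\mu_i+a-i\}$ is the lift of $I$ to $[k,k+N)$. The next lemma plays the role of Lemma~\ref{Vanishing}(ii).

\begin{lem}
\label{Bott}
Let $\mu$ and $\mu'$ be dominant weights of $GL_a$, and put $x_i=\mu_i+a-i$ and $x'_i=\mu'_i+a-i$. If $\Hom(\Sigma^{\mu'}\cU^\vee,\Sigma^\mu\cU^\vee)\neq0$, then the $x_i$ can be matched with the $x'_j$ so that each matched pair satisfies $x\geq x'$ or $x\leq x'-N$.
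\end{lem}
\begin{proof}
Some summand $\Sigma^\kappa\cU^\vee$ of $\Sigma^\mu\cU^\vee\otimes(\Sigma^{\mu'}\cU^\vee)^\vee$ has non-zero cohomology. By Bott's theorem, none of the numbers $\kappa_i+N+1-i$ lies in $\{1,\dots,N-a\}$. If $t$ of them exceed $N-a$, then $\kappa_t\geq t-a$ when $t>0$, and $\kappa_{t+1}\leq t-N$ when $t<a$.

Weyl's inequalities for a summand $\kappa$ of a tensor product of representations with highest weights $\alpha$ and $\beta$ say that $\kappa_{i+j-1}\leq\alpha_i+\beta_j$ and $\kappa_{i+j-a}\geq\alpha_i+\beta_j$, whenever the indices are in range \cite{Fulton}. Here $\alpha=\mu$ and $\beta_j=-\mu'_{a+1-j}$. So $\kappa_t\leq\mu_i-\mu'_{a-t+i}$ for $i\leq t$, and $\kappa_{t+1}\geq\mu_i-\mu'_{i-t}$ for $i>t$. These give $x_i\geq x'_{a-t+i}$ and $x_i\leq x'_{i-t}-N$ respectively.
\end{proof}

\begin{lem}
\label{Convex}
Every cost function which is strictly convex on $\{0,\dots,N-1\}$ is admissible.
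\end{lem}
\begin{proof}
By translation we may take $k=0$ in \eqref{Monge}. The $N$-periodic function $\delta(x)=\phi(x)-\phi(x-l)$ is strictly decreasing on $[0,l)$ and strictly increasing on $[l,N)$. Lift $I$ to $[0,N)$ and $J$ to $[l,l+N)$, and match them by Lemma~\ref{Bott}. A matched pair satisfies either $l\leq x'\leq x<N$ or $0\leq x\leq x'-N<l$. In both cases $\delta(x)\geq\delta(x')$, with equality only if $x\equiv x'$ modulo $N$. Summing gives the inequality in \eqref{Monge}, which is strict because $I\neq J$.
\end{proof}

\subsection{Generation}

Take $\phi(x)=x+\eta2^x$ for $0\leq x<N$, where $\eta>0$ is small. This is strictly convex. Changing the exit from $0$ to $k\in(0,N)$ changes the linear part of the cost of $I$ by $N\,|I\cap[0,k)|-ak$. These numbers are all non-negative exactly when $\lambda_i+a-i\leq N(a-i)/a$ for all $i$, that is, when $\lambda$ is upper triangular. The term $\eta2^x$ breaks ties lexicographically.

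So $(I,k)$ is optimal exactly when $I-k$ is the minimal diagram in its orbit. The optimal exits for $I$ thus form a coset of $o(I)\Z$, where $o(I)$ is the orbit length. Choosing the least non-negative one for every $I$ gives precisely the bundles \eqref{FonarevCollection}. Proposition~\ref{Selection} and Lemma~\ref{Convex} then prove Fonarev's conjecture.

\begin{thm}[Theorem~\ref{Thm2}, fullness]
The bundles \eqref{FonarevCollection} form a full exceptional sequence.\qed
\end{thm}

\subsection{The residual category}

Call $I$ \emph{short} if $o(I)<N$, so that $o(I)\leq N/2$. Every other subset has a unique optimal exit in $[0,N)$, and these give the rectangular part. Let $\pi$ be the projection onto $\cR$ which kills the rectangular part. Given any choice as in Proposition~\ref{Selection}, mutate the terms of the short subsets to the front, keeping their order. This shows that the objects $\pi X(I,k_I)$, for short $I$, form a full exceptional sequence in $\cR$.

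\begin{lem}
For short $I$, the object $Z_I=\pi X(I,k)$ is the same for all optimal exits $k\in[0,N)$.
\end{lem}
\begin{proof}
Let $p=(I,k)$ and $p'=(I,k+o(I))$ be consecutive optimal pairs with exits in $[0,N)$, and let $J\neq I$ be short. The first and last optimal exits of $J$ in $[0,N)$ differ by $N-o(J)\geq N/2\geq o(I)$. Suppose that the corresponding pairs $q$ and $q'$ both lie between $p$ and $p'$. Then $o(I)=o(J)=N/2$, so $p'=p+N/2$ and $q'=q+N/2$. Now $q>p$ implies $q'>p'$, a contradiction.

We can therefore choose the optimal pairs of all other short subsets outside the interval from $p$ to $p'$. By Proposition~\ref{Selection} and Lemma~\ref{Replace}, $X(p')$ is then the mutation of $X(p)$ through members of the rectangular part. Hence the two objects have the same projection.
\end{proof}

\begin{thm}[Theorem~\ref{Thm2}, residual category]
The objects $Z_I$, for short $I$, are exceptional and mutually orthogonal, and they generate $\cR$. Up to shift, the induced polarisation $\pi\circ\Phi$ sends $Z_I$ to $Z_{I+1}$.
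\end{thm}
\begin{proof}
We have seen that they are exceptional and generate. Given short $I\neq J$, choose the first optimal exit for $I$ in $[0,N)$, which is less than $N/2$, and the last one for $J$, which is at least $N/2$. Then $Z_I$ precedes $Z_J$ in an exceptional sequence, so $\Hom(Z_J,Z_I)=0$. Exchanging $I$ and $J$ gives orthogonality.

Let $k<N/2$ be the first optimal exit for $I$. Then $Z_I$ differs from $X(I,k)$ by cones on members of the rectangular part with exits at most $k$. Their twists by $\mathcal{O}(1)$ still belong to the rectangular part, since $k+1<N$. So $\pi\Phi Z_I=\pi X(I+1,k+1)=Z_{I+1}$.
\end{proof}

\begin{rmk}
Every short subset has $c_I=0$. The $Z_I$ are thus analogues of the disjoint vanishing cycles in the zero-fibre of the resonant Morsification of \cite{HS}. For some $(a,N)$ there are also free orbits with $c_I=0$. In Fonarev's collection these belong to the rectangular part, and we do not address whether they too can be split off orthogonally.
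\end{rmk}

\end{document}
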